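\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathsf E}
\newcommand{\PP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\langle\omega\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\title{On the efficient separation of scale and variance for Gaussian random fields observed on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all bounded sets $E\subset\R^d$ on which the scale and the variance of a Mat\'ern random field with a given anisotropy can be separated. They are the sets for which $\I(E)=\int_0^1N(E,\eps)\eps^3\,d\eps$ is infinite, where $N(E,\eps)$ is the packing number. The known results for $d\le3$, $d=4$ and $d>4$ are special cases. The same integral gives the accuracy of estimation. When the smoothness and anisotropy are known, the minimax mean squared error on any large finite design $X$ has order $1/\I(X)$. Maximum likelihood attains this order, and it is asymptotically normal and efficient whenever $\I(X)\to\infty$. These conclusions persist when the smoothness and anisotropy are also estimated, provided the sites do not cluster too strongly. Grids and random samples both qualify. In dimension four we compute the efficient variance explicitly.
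\end{abstract}

\section{Introduction}

Spatial data usually consist of one realization of a random field $Y$, recorded at finitely many sites of a bounded open region $\Omega\subset\R^d$. The sites may be scattered, clustered or confined to a thin part of $\Omega$. This paper asks how their geometry limits what can be learned about the covariance. We use the model of Anderes \cite{And},
\begin{equation}\label{model}
Y(t)=\sigma Z(\alpha Mt),\qquad
\operatorname{cov}(Z(x),Z(y))=\frac{|x-y|^\nu\mathcal K_\nu(|x-y|)}{2^{\nu-1}\Gamma(\nu)}.
\end{equation}
Here $Z$ is a mean zero Gaussian field with Mat\'ern covariance of smoothness $\nu>0$, $\sigma^2$ is the variance, $\alpha$ is the scale, and the matrix $M$, of determinant one, is a geometric anisotropy. Observations are free of noise.

Whether $\sigma$ can be told apart from $\alpha$ is known to depend on dimension. For $d\le3$, Zhang \cite{Zhang} showed that parameters with the same value of $\sigma^2\alpha^{2\nu}$ give equivalent measures. For $d>4$ and known $\nu$, Anderes \cite{And} built strongly consistent estimates of $\sigma$, $\alpha$ and $M$ from increments on a grid. Pillai \cite{Pil} proved orthogonality for $d=4$, after Bolin and Kirchner \cite{BK} had found the same threshold for fields with Dirichlet boundary conditions. Castruccio \cite{Cas} has since extended the dichotomy to spectral densities with a power law expansion. These orthogonality results concern sites that fill an open set.

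To see what should replace the dimension for a general bounded set $E$, let $N(E,\eps)$ be the largest number of points of $E$ with mutual distances at least $\eps$. Informally, $E$ carries $N(E,\eps)$ nearly independent contrasts of wavelength $\eps$. Changing $\alpha$ with $\sigma^2\alpha^{2\nu}$ held fixed changes the variance of each by a relative amount of order $\eps^2$, so each carries information of order $\eps^4$. Summing over dyadic values of $\eps$ suggests the quantity
\begin{equation}\label{defI}
\I(E)=\int_0^1N(E,\eps)\,\eps^3\,d\eps .
\end{equation}
In Section \ref{sec2} we show that this count is correct, with no regularity assumption on the set. Divergence of $\I$ is necessary and sufficient for separating $\sigma$ from $\alpha$, and $\I^{-1/2}$ is the optimal rate on every large finite design. We also prove that the exact maximum likelihood estimate attains this rate and is efficient. Under a mild condition on nearest neighbor distances the estimate may be taken jointly over $(\sigma,\alpha,\nu,M)$. Section \ref{sec3} extends the criterion to other covariances.

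Most of the literature on estimation concerns $\sigma^2\alpha^{2\nu}$ with $\nu$ known and $d\le3$; see \cite{Ying,DZM,WL,KS}. Stein \cite[Section 6.7]{Stein} studied the information for all the isotropic parameters in a periodic version of the model. Loh, Sun and Wen \cite{LSW} adapted quadratic variations to several irregular sampling schemes, and \cite{KKM} proves consistency of likelihood estimates of $\nu$ on quasi-uniform designs in closed manifolds. Simas and Wallin \cite{SW} obtain local asymptotic normality for the leading spectral coefficient and the smoothness on cubic grids, with the remaining parameters held fixed.

Two recent works give limit theorems for $\alpha$ itself. Castruccio \cite{Cas} constructs an asymptotically normal estimate for $d\ge4$ by regression on tapered Fourier coefficients. It allows unknown $\nu$, but uses a grid or the whole sample path and takes the anisotropy as known. Its rates agree with ours on grids. Qaqish et al., in work we know through the account in \cite{Cas}, prove asymptotic normality of the joint maximum likelihood estimate in the isotropic model with measurement error. That is a different experiment, with different rates when $d>4$. What we add is the criterion and the minimax rate on arbitrary sets, and an efficient estimate from scattered exact observations with $\nu$ and $M$ both unknown.

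Finally we record where our tools come from. Lemma \ref{bern} is a Bernstein inequality of the kind used in scattered data approximation \cite{NWW}, and Lemma \ref{jack} uses the Fourier argument of Strang and Fix \cite{SF}. The link between spectra of embeddings and dimension is well known for regular fractals \cite{Tri}. Lemma \ref{full} is the standard count for porous sets, and the contrasts in Lemma \ref{contrast} descend from the increments of \cite{And,LSW}. The passage from Hellinger bounds to maximum likelihood follows Ibragimov and Has'minskii \cite{IH}. The proof of Theorem \ref{four} uses tapered exponentials, as do \cite{Pil,Cas}.

\section{The geometric anisotropic Mat\'ern class on general sets}\label{sec2}

The covariance of (\ref{model}) is $\int e^{i\omega\cdot(x-y)}f(\omega)\,d\omega$, where
\begin{equation}\label{spec}
f(\omega)=m\,(\kappa+\omega^TA\omega)^{-s}
\end{equation}
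and
\[
s=\nu+\frac d2,\qquad \kappa=\alpha^2,\qquad A=(M^TM)^{-1},\qquad
m=\frac{\Gamma(s)}{\pi^{d/2}\Gamma(\nu)}\,\sigma^2\alpha^{2\nu}.
\]
Write $A=e^H$ with $H$ symmetric and of trace zero. As in \cite{And} we take $M$ upper triangular with positive diagonal, so that $M$ is a smooth function of $H$.

\subsection{Separating $\sigma$ from $\alpha$ on an arbitrary set}

\begin{theorem}\label{dich}
Let $E\subset\R^d$ be bounded and infinite. Consider the laws of $\{Y(t):t\in E\}$ under two distinct parameter values $(\sigma_1,\alpha_1,\nu_1,M)$ and $(\sigma_2,\alpha_2,\nu_2,M)$. They are equivalent if
\[
\nu_1=\nu_2,\qquad \sigma_1^2\alpha_1^{2\nu_1}=\sigma_2^2\alpha_2^{2\nu_2}\qquad\text{and}\qquad \I(E)<\infty .
\]
In every other case they are orthogonal.
\end{theorem}

If $E$ is dense in an open set then $N(E,\eps)\asymp\eps^{-d}$, and we recover the threshold of \cite{Zhang,And,Pil}. In general, separation is possible when the upper box dimension of $E$ exceeds four and impossible when it is below four. At the threshold, a set with $N(E,\eps)\asymp\eps^{-4}(\log 1/\eps)^{-\beta}$ as $\eps\to0$ allows separation exactly when $\beta\le1$. In particular a smooth four dimensional surface in any $\R^d$ suffices.

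Hausdorff dimension does not decide the question. For $a>0$ the set $\{k/|k|^{1+a}:k\in\Z^5,\ k\ne0\}$ is a single sequence converging to the origin, and it has $N(E,\eps)\asymp\eps^{-5/(1+a)}$. It separates $\sigma$ from $\alpha$ exactly when $a\le1/4$.

\subsection{Estimating $\sigma$, $\alpha$, $\nu$ and $M$ in any dimension}

A \emph{design} is a set $X\subset\Omega$ of $n\ge2$ points. Put $h=n^{-1/d}$ and let $r_x$ be the distance from $x\in X$ to its nearest neighbor in $X$. Given $K>0$, we call $X$ \emph{$K$-spread} if
\begin{equation}\label{spread}
\frac1n\sum_{x\in X}\log_+^4(h/r_x)\le K .
\end{equation}
This allows large holes and some very close pairs. The grids $\Omega\cap\Z^d/j$ are $K$-spread for a fixed $K$ and all large $j$. For independent sites drawn from a bounded density we have $\PP(r_x<he^{-t})\le Ce^{-dt}$, so (\ref{spread}) holds with probability at least $1-C'/K$.

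Every design has $N(X,\eps)\le C\min(n,\eps^{-d})$ for $\eps\le1$. In a $K$-spread design at least half the points have $r_x\ge h\exp(-(2K)^{1/4})$, so $N(X,\eps)\ge c\,\eps^{-d}$ for $h\le\eps\le1$. Hence
\begin{equation}\label{orders}
\I(X)\asymp\begin{cases}1,&d\le3,\\ \log n,&d=4,\\ n^{1-4/d},&d>4\end{cases}
\end{equation}
for $K$-spread designs, and the upper bounds hold for all designs. Note also that $1/4\le\I(X)\le n/4$.

We treat two settings together.
\begin{itemize}
\item[(A)] The design is arbitrary, $\nu$ and $M$ are known, and $(\log m,\kappa)$ ranges over a box $\Theta$.
\item[(B)] The design is $K$-spread for a fixed $K$, and $(\log m,s,H,\kappa)$ ranges over a box $\Theta$.
\end{itemize}
A box is a product of nondegenerate compact intervals, on which $\kappa>0$ and $s>d/2$. Some condition on the design is needed in (B). If $X$ lies in a hyperplane and $M$ is unknown, then $\alpha$ is not even identifiable.

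The estimates of $\log m$ and $s$ are almost perfectly correlated (compare \cite{BF,SW}), so we replace $\log m$ by $\tau=\log m+2s\log h$. Let $\eta=\tau$ in (A) and $\eta=(\tau,s,H)$ in (B), and put
\[
\theta=(\eta,\kappa),\qquad z=\bigl(\sqrt n\,\eta,\ \sqrt{\I(X)}\,\kappa\bigr).
\]
A hat on a parameter denotes any measurable maximizer over $\Theta$ of the exact likelihood of $\{Y(x):x\in X\}$.

\begin{theorem}\label{rate}
In either setting there are positive constants $c,C,n_0$, not depending on the design, such that for $n\ge n_0$, $\theta\in\Theta$ and $0\le t\le\sqrt n$,
\begin{equation}\label{tail}
\PP_\theta\Bigl(n|\hat\eta-\eta|^2+\I(X)\,|\hat\alpha^2-\alpha^2|^2\ge t^2\Bigr)\le Ce^{-ct^2}.
\end{equation}
Moreover, with the infimum taken over all estimates,
\begin{equation}\label{minimax}
\frac c{\I(X)}\le\inf_{\tilde\alpha}\sup_{\Theta}\E_\theta(\tilde\alpha-\alpha)^2
\le\sup_\Theta\E_\theta(\hat\alpha-\alpha)^2\le\frac C{\I(X)},
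\end{equation}
and the same inequalities hold for $\sigma$.
\end{theorem}

Thus in setting (B) the parameters $\nu$ and $M$ are estimated at rate $n^{-1/2}$ in every dimension, and not knowing them does not change the rate for $\sigma$ and $\alpha$.

\begin{corollary}\label{strong}
In either setting, let $X_1,X_2,\ldots$ be designs with $\I(X_j)/\log j\to\infty$. Then the maximum likelihood estimates of all the unknown parameters among $\sigma,\alpha,\nu,M$ converge to the true values with probability one.
\end{corollary}

The corollary applies to the grids $\Omega\cap\Z^d/j$ with $d>4$ used in \cite{And}, now with $\nu$ unknown, and to dyadic grids when $d=4$. The next theorem gives the limit law as soon as the information diverges, however slowly.

\begin{theorem}\label{lan}
In either setting, fix a true parameter in the interior of $\Theta$ and a sequence of designs with $\I(X)\to\infty$. Let $\dot\ell_n$ and $J_n$ be the score and the Fisher information for $z$ at the true value. The eigenvalues of $J_n$ are eventually bounded away from $0$ and $\infty$, and uniformly for $y$ in bounded sets
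\begin{equation}\label{LAN}
\log\frac{d\PP_{z+y}}{d\PP_z}=y^T\dot\ell_n-\tfrac12y^TJ_ny+o_P(1).
\end{equation}
Furthermore $\hat z-z=J_n^{-1}\dot\ell_n+o_P(1)$ and $J_n^{1/2}(\hat z-z)\to\mathcal N(0,\Id)$ in distribution.
\end{theorem}

The expansion of $\hat z-z$ says that the estimate is asymptotically efficient in the sense of H\'ajek and Le Cam (see \cite{IH}).

\medskip
\emph{Remark:} Our estimation results use a compact parameter set, which the increment estimates of \cite{And} do not need. We make no claim about limit laws when $\I(X)$ stays bounded.

\subsection{Estimating $\alpha$, when $d=4$}

In the critical dimension the information is spread evenly over all scales. As a result the limiting variance does not depend on the fine arrangement of the sites.

\begin{theorem}\label{four}
Let $d=4$ and let $\partial\Omega$ have Lebesgue measure zero. In either setting, take a sequence of designs with $n\to\infty$ such that $\sup_{y\in F}\operatorname{dist}(y,X)\le n^{-1/4+o(1)}$ for each compact $F\subset\Omega$. If the true parameter is interior to $\Theta$, then
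\[
\sqrt{\log n}\,(\hat\alpha-\alpha)\to\mathcal N\Bigl(0,\ \frac{16\pi^2}{(\nu+2)^2\alpha^2|\Omega|}\Bigr)
\]
in distribution, and $\hat\sigma-\sigma=-(\nu\sigma/\alpha)(\hat\alpha-\alpha)+o_P((\log n)^{-1/2})$.
\end{theorem}

The estimate in \cite[Corollary 2]{Cas}, with frequency cutoff of order $n^{1/4}$ and a smooth taper $\chi$ supported in $\Omega$, has this variance with $1/|\Omega|$ replaced by the strictly larger number $\int\chi^4/(\int\chi^2)^2$. It is observed there that the infimum over tapers is the inverse Whittle information. Theorems \ref{lan} and \ref{four} show that this value is the true information bound and that maximum likelihood attains it.

\section{Beyond the Mat\'ern}\label{sec3}

The criterion in Theorem \ref{dich} uses only the sign and size of the relative difference between two spectral densities. For $\gamma>0$ put
\[
\I_\gamma(E)=\int_0^1N(E,\eps)\,\eps^{2\gamma-1}d\eps,
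\]
so that $\I=\I_2$. Write $\om=(1+|\omega|^2)^{1/2}$.

\begin{theorem}\label{general}
Let two mean zero stationary Gaussian fields on $\R^d$ have spectral densities $f_1\asymp f_2\asymp\om^{-2s}$, where $s>d/2$. Suppose that for some $\gamma>0$ the function $|\omega|^\gamma(f_2/f_1-1)$ lies between two positive constants for all large $|\omega|$. Then their laws on a bounded set $E$ are equivalent if $\I_\gamma(E)<\infty$ and orthogonal otherwise.
\end{theorem}

When $E$ has an interior point, the condition $\I_\gamma(E)<\infty$ reads $2\gamma>d$, in agreement with \cite{SY,Cas}. As an example, let $Y_1,Y_2$ be independent Mat\'ern fields with known parameters and $\nu_1<\nu_2$. Different values of $c>0$ in $Y_1+\sqrt c\,Y_2$ give orthogonal laws on $E$ exactly when $\int_0^1N(E,\eps)\eps^{4(\nu_2-\nu_1)-1}d\eps=\infty$.

\appendix
\section{Proofs}

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on $d,\Omega,\Theta,K$ and on fixed exponents and comparison constants, but not on $X$, $\eps$ or $\theta$. An $\eps$-cube is a set $\eps(k+[0,1)^d)$ with $k\in\Z^d$. By comparing volumes, the number of $\eps$-cubes meeting $X$ is $\asymp N(X,\eps)$, and
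\begin{equation}\label{doubling}
N(X,\eps/a)\le(2a+1)^dN(X,\eps),\qquad a\ge1 .
\end{equation}

For a complex measure $u$ with bounded support, $\|u\|$ is its total variation and $\hat u(\omega)=\int e^{i\omega\cdot x}du(x)$. Its \emph{dilate} at scale $\eps$ is its image $v$ under $x\mapsto x/\eps$, so $\hat v(\xi)=\hat u(\xi/\eps)$. A vector $u\in\R^X$, with Euclidean norm $|u|$, is identified with $\sum u_x\delta_x$. For matrices, $\|\cdot\|_2$ is the spectral norm and $\|\cdot\|_F$ is the Frobenius norm.

For a real even integrable $g$, let $\Sigma[g]$ be the symmetric matrix with $u^T\Sigma[g]u=\int|\hat u|^2g$. Given a spectral density $f\asymp\om^{-2s}$ with $\nu=s-d/2>0$, define
\[
T[g]=\Sigma[f]^{-1/2}\,\Sigma[fg]\,\Sigma[f]^{-1/2}.
\]
The Rayleigh quotient of $T[g]$ at $\Sigma[f]^{1/2}u$ is $\int g\,d\pi_u$, where $\pi_u$ is the probability measure proportional to $|\hat u|^2f\,d\omega$. Equivalently, $T[g]$ represents $PgP$ on the range of $P$, where $P$ is the orthogonal projection of $L^2(\R^d)$ onto the span of the functions $f^{1/2}e^{i\omega\cdot x}$, $x\in X$. Hence $T[g]^2\le T[g^2]$. If $|g|\le g'$ then $-T[g']\le T[g]\le T[g']$. In that case both norms of $T[g]$ are at most those of $T[g']$; for the Frobenius norm use $\tr\{(T[g']-T[g])(T[g']+T[g])\}\ge0$.

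\begin{lemma}\label{sieve}
Let $v$ be a complex measure with bounded support, let $v_k$ be its restriction to $k+[0,1)^d$, and put $[v]^2=\sum_k\|v_k\|^2$. For $b>d$,
\[
\int_{|\xi|\ge1}|\hat v|^2|\xi|^{-b}d\xi\lesssim[v]^2 .
\]
If every $v_k$ annihilates the polynomials of degree less than $p$, then also $\int_{|\xi|\le1}|\hat v|^2|\xi|^{-2p}d\xi\lesssim[v]^2$.
\end{lemma}

\begin{proof}
With $a_{k\beta}=\int(x-k)^\beta dv_k$ for multi-indices $\beta$, we have $|a_{k\beta}|\le\|v_k\|$ and
\[
\hat v(\xi)=\sum_\beta\frac{(i\xi)^\beta}{\beta!}\sum_ka_{k\beta}e^{ik\cdot\xi}.
\]
By Parseval's identity each inner sum has $L^2$ norm at most $(2\pi)^{d/2}[v]$ on the unit ball. Since $\sum1/\beta!=e^d$, we get $\int_{|\xi|\le1}|\hat v|^2\lesssim[v]^2$. Under the moment condition only $|\beta|\ge p$ occurs, and then $|\xi^\beta|\le|\xi|^p$, which gives the second claim. Multiplying $v$ by $e^{i\xi_0\cdot x}$ does not change $[v]$, so the integral of $|\hat v|^2$ over any unit ball is $\lesssim[v]^2$. Summing over a lattice of such balls gives the first claim.
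\end{proof}

\begin{lemma}\label{bern}
If $\eps\le1$ and $u\neq0$ is supported on points with mutual distances at least $\eps$, then $\int(\eps\om)^\nu d\pi_u\lesssim1$.
\end{lemma}

\begin{proof}
Fix a smooth $\psi$ supported in the open unit ball with $\psi(0)=1$, and write $\psi(x)=\int e^{i\xi\cdot x}g(\xi)d\xi$. Since $g$ decays rapidly and $\eps\om\le\langle\eps\omega\rangle$,
\[
|u|^2=\sum_{x,y}u_xu_y\,\psi\Bigl(\frac{x-y}\eps\Bigr)=\eps^d\int|\hat u|^2g(\eps\omega)\,d\omega
\lesssim\eps^d\int|\hat u|^2(\eps\om)^{-2s}d\omega .
\]
The dilate $v$ has a bounded number of atoms in each unit cube, so $[v]\lesssim|u|$. As $2s-\nu>d$, Lemma \ref{sieve} gives
\[
\int_{|\omega|\ge1/\eps}|\hat u|^2(\eps\om)^{\nu-2s}d\omega\lesssim\eps^{-d}|u|^2\lesssim\int|\hat u|^2(\eps\om)^{-2s}d\omega .
\]
On the remaining frequencies $\eps\om\le\sqrt2$.
\end{proof}

\begin{lemma}\label{jack}
Let $\gamma>0$ and $\eps\le1$. There is a subspace of $\R^X$ of codimension $\lesssim N(X,\eps)$ whose nonzero elements satisfy $\int(\eps\om)^{-\gamma}d\pi_u\lesssim1$.
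\end{lemma}

\begin{proof}
Take an integer $p\ge2$ with $2p>2s+\gamma+d$. Let $\varphi$ be the $p$-fold convolution of the indicator of $[-\frac12,\frac12]^d$, so $\hat\varphi(\xi)=\prod_j(2\sin(\xi_j/2)/\xi_j)^p$. Impose on the dilate $v$ of $u$ the conditions $(v*\varphi)(k)=0$ for all $k\in\Z^d$. Because $\varphi$ has compact support, only $\lesssim N(X,\eps)$ of them are nontrivial. By Poisson summation they imply
\[
\sum_{k\in\Z^d}\hat v(\xi+2\pi k)\,\hat\varphi(\xi+2\pi k)=0,
\]
where the series converges absolutely and locally uniformly.

Let $|\xi|\le1$. Then $\hat\varphi(\xi)\gtrsim1$. For $k\ne0$, the factor of $\hat\varphi$ with the largest $|k_j|$ shows that $|\hat\varphi(\xi+2\pi k)|\lesssim|\xi|^p|k|^{-p}$. Since $\sum_{k\neq0}|k|^{2s-2p}<\infty$, the Cauchy--Schwarz inequality gives
\[
|\hat v(\xi)|^2|\xi|^{-2p}\lesssim\sum_{k\ne0}|\hat v(\xi+2\pi k)|^2|k|^{-2s}.
\]
Integrating, $\int_{|\xi|\le1}|\hat v|^2|\xi|^{-2s-\gamma}\lesssim\int_{|\xi|>1}|\hat v|^2|\xi|^{-2s}$. With $\xi=\eps\omega$ we have $\eps\om\ge|\xi|$ everywhere and $\eps\om\asymp|\xi|$ for $|\xi|>1$. The lemma follows.
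\end{proof}

\begin{lemma}\label{eig}
Let $\lambda_1\ge\dots\ge\lambda_n>0$ be the eigenvalues of $T[\om^{-\gamma}]$, where $\gamma>0$.
\begin{itemize}
\item[(i)] There are constants $0<c_1\le1\le C_1$ such that for $0<\eps\le1$,
\[
\#\{i:\lambda_i\ge c_1\eps^\gamma\}\ge N(X,\eps),\qquad \#\{i:\lambda_i>C_1\eps^\gamma\}\lesssim N(X,\eps).
\]
\item[(ii)] $\sum\lambda_i^2\asymp\I_\gamma(X)$.
\item[(iii)] For each $R\ge1$ there are $c>0$ and $n_0$ such that, for $n\ge n_0$ and every $t>0$, at least $cn$ of the $\lambda_i$ lie outside $[t,Rt]$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the vectors supported on a fixed set of $N(X,\eps)$ points with mutual distances at least $\eps$. For them, Lemma \ref{bern} and Jensen's inequality give $\int(\eps\om)^{-\gamma}d\pi_u\gtrsim1$. This, Lemma \ref{jack} and the min--max principle prove (i).

Since $\lambda_i\le1$, we have $\sum\lambda_i^2=\int_0^12t\,\#\{\lambda_i>t\}\,dt$. The substitutions $t=c_1\eps^\gamma$ and $t=C_1\eps^\gamma$ give (ii).

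For (iii) we may suppose that more than $n/2$ eigenvalues lie in $[t,Rt]$, so $t\le1$. Define $\eps_1,\eps_2$ by $C_1\eps_1^\gamma=t/2$ and $c_1\eps_2^\gamma=2Rt$. By (i), $N(X,\eps_1)\gtrsim n$, and then $N(X,\eps_2)\gtrsim n$ by (\ref{doubling}). For large $n$ this forces $\eps_2\le1$, because $N(X,1)\lesssim1$. Now (i) provides $\gtrsim n$ eigenvalues of size at least $2Rt$.
\end{proof}

In Lemmas \ref{deriv}--\ref{sep} we work in setting (A) or (B). We write $f_\theta$ for (\ref{spec}), $\Sigma_\theta=\Sigma[f_\theta]$ and $\I=\I(X)$. With derivatives taken in the coordinates of $z$, put
\[
S_a=\Sigma_\theta^{-1/2}(\partial_a\Sigma_\theta)\Sigma_\theta^{-1/2},\qquad
S_{ab}=\Sigma_\theta^{-1/2}(\partial_a\partial_b\Sigma_\theta)\Sigma_\theta^{-1/2}.
\]

\begin{lemma}\label{deriv}
Let $w=1$ in setting (A) and $w=1+|\log(h\om)|$ in setting (B). Uniformly on $\Theta$,
\[
\|T[w^2]\|_F^2\lesssim n,\qquad\|S_a\|_F\lesssim1,\qquad\|S_a\|_2\lesssim\I^{-1/4},\qquad\|S_{ab}\|_F\lesssim\I^{-1/2}.
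\]
\end{lemma}

\begin{proof}
The first bound is trivial in (A). In (B) use $w^2\lesssim1+(h\om)^{-d/4}+\log_+^2(h\om)$. By Lemma \ref{eig}(ii),
\[
\|T[(h\om)^{-d/4}]\|_F^2\lesssim h^{-d/2}\int_0^1\min(n,\eps^{-d})\,\eps^{d/2-1}d\eps\lesssim n .
\]
Number the points so that $r_1\le\dots\le r_n$ and put $\eps_j=\min(r_j,h)$. The points numbered $j,\dots,n$ have mutual distances at least $\eps_j$, and
\[
\log_+^2(h\om)\lesssim\log_+^2(h/r_j)+(\eps_j\om)^\nu .
\]
By Lemma \ref{bern} and the min--max principle, the $j$th largest eigenvalue of $T[\log_+^2(h\om)]$ is $\lesssim1+\log_+^2(h/r_j)$. Squaring and using (\ref{spread}) completes the first bound.

Next, $\log f_\theta=\tau-s\log\{h^2(\kappa+\omega^Te^H\omega)\}$. So in absolute value $\partial_\eta f$ and $\partial_\eta\partial_\kappa f$ are $\lesssim wf$, the derivatives $\partial_\eta^2f$ are $\lesssim w^2f$, and $\partial_\kappa f$ and $\partial^2_\kappa f$ are $\lesssim\om^{-2}f$. We also have
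\[
\|T[w]\|_F\lesssim n^{1/2},\quad\|T[w]\|_2\le\|T[w^2]\|_F^{1/2}\lesssim n^{1/4},\quad
\|T[\om^{-2}]\|_F\asymp\I^{1/2},\quad\|T[\om^{-2}]\|_2\le1 .
\]
Passing to $z$ divides by $n^{1/2}$ for each $\eta$ derivative and by $\I^{1/2}$ for each $\kappa$ derivative. The remaining bounds follow because $1\lesssim\I\lesssim n$.
\end{proof}

Call a cube \emph{$L$-full} for a set of points if each of its $L^d$ congruent half-open subcubes contains one of the points.

\begin{lemma}\label{full}
For each integer $L\ge2$ there is a constant $C_L$ with the following property. For every $K$-spread design with $n\ge C_L$ there is an $\eps\in[h,C_Lh]$ such that at least $n/C_L$ of the $\eps$-cubes are $L$-full.
\end{lemma}

\begin{proof}
Let $N_j$ and $F_j$ count the $L^jh$-cubes that meet $X$ and that are $L$-full, respectively. We saw before (\ref{orders}) that $N_0\ge c_0n$. Also $N_k\le C_0L^{-dk}n$ as long as $L^kh\le1$. A cube that is not full has at most $L^d-1$ occupied subcubes, so $N_{j-1}\le(L^d-1)N_j+F_j$. Iterating,
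\[
c_0n\le C_0(1-L^{-d})^kn+L^{dk}(F_1+\dots+F_k).
\]
Fix $k$ so that the first term on the right is at most $c_0n/2$. For large $n$ we have $L^kh\le1$, and then some $F_j$ is at least $c_0n/(2kL^{dk})$.
\end{proof}

The next lemma shows that one full cube detects any change of the parameters. For $\zeta=(\rho,s,H,k)$, with $\rho\in\R$, $k\in[0,1]$ and $(s,H)$ in the range allowed by $\Theta$, put
\[
g_\zeta(\xi)=e^\rho(k+\xi^Te^H\xi)^{-s}.
\]
Fix an even integer $p\ge1+\max_\Theta s$ and let $\nu_0=\min_\Theta\nu$. Let $\Psi(\xi)$ equal $|\xi|^{-2p}$ for $|\xi|\le1$ and $|\xi|^{-d-\nu_0}$ otherwise. Direct differentiation gives
\begin{equation}\label{env}
g_\zeta+|\nabla_\zeta g_\zeta|\lesssim e^\rho\,\Psi .
\end{equation}

\begin{lemma}\label{contrast}
There is an integer $L\ge2$ with the following property. Suppose $[0,1)^d$ is $L$-full for a finite subset $F$, and $\zeta\ne\zeta'$ have $k,k'\le1/L$. Then there is a real measure $v$ on $F$ with $\|v\|\le1$, annihilating the polynomials of degree less than $p$, such that
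\[
\Bigl|\int|\hat v|^2(g_\zeta-g_{\zeta'})\,d\xi\Bigr|\ge L^{-1}(e^\rho+e^{\rho'})\min(1,|\zeta-\zeta'|).
\]
\end{lemma}

\begin{proof}
Suppose there is a counterexample $F_L,\zeta_L,\zeta_L'$ for every $L$. Adding a constant to both $\rho$ and $\rho'$, we may assume $e^\rho+e^{\rho'}=1$. Put
\[
G_L=(g_{\zeta_L}-g_{\zeta'_L})/\min(1,|\zeta_L-\zeta_L'|).
\]
By (\ref{env}) and the mean value theorem, $|G_L|\lesssim\Psi$. We first show that a subsequence converges pointwise on $\R^d\setminus\{0\}$ to a function $G\not\equiv0$. Write $q=\xi^Te^H\xi$ and $q'=\xi^Te^{H'}\xi$, where $H,H'$ now denote subsequential limits.

If $|\zeta_L-\zeta_L'|$ stays away from zero, we can take $G$ to be a positive multiple of $\beta q^{-s}-\beta'q'^{-s'}$, where $\beta,\beta'\ge0$, $\beta+\beta'=1$ and $(\beta,s,H)\ne(\beta',s',H')$. If this function vanished, homogeneity would give $s=s'$ and $q'$ would be proportional to $q$. Since both determinants are one, $H=H'$ and $\beta=\beta'$ would follow.

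Otherwise we may assume $|\zeta_L-\zeta_L'|\to0$, and take $G$ to be a derivative along a unit vector $(a_1,a_2,\dot H,a_3)$:
\[
G=\tfrac12q^{-s}\Bigl(a_1-a_2\log q-s\,\frac{\xi^TB\xi+a_3}{q}\Bigr).
\]
Here $B$ is the derivative of $e^H$ in the direction $\dot H$. It satisfies $\tr(e^{-H}B)=\tr\dot H=0$, and it vanishes only if $\dot H=0$. If $G$ vanished, its behavior along rays would give $a_2=a_3=0$ and $sB=a_1e^H$. The trace condition would then give $a_1=0$ and $B=0$, which is impossible.

In both cases $G$ is even and continuous away from the origin. Moreover $G(r\xi)$ is a finite sum of terms $c_j(r)G^{(j)}(\xi)$, with $c_j$ real analytic on $(0,\infty)$ and $|G^{(j)}|\lesssim\Psi$.

Now let $\psi\in C_c^\infty((0,1)^d)$ be real and put $\varphi=\Delta^{p/2}\psi$, where $\Delta$ is the Laplacian. Choose one point of $F_L$ in each subcube. Let $P_L$ be a least squares fit to $\varphi$ at these points by a polynomial of degree less than $p$, and put
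\[
v_L=L^{-d}\sum_x(\varphi-P_L)(x)\,\delta_x .
\]
Then $v_L$ annihilates such polynomials and $\|v_L\|\le\sup|\varphi|$, so $|\hat v_L(\xi)|\le C_\psi\min(1,|\xi|^p)$. The normal equations consist of Riemann sums, and $\varphi$ is orthogonal to these polynomials. Hence $P_L\to0$ and $\hat v_L\to\hat\varphi$ pointwise. By the choice of the counterexamples, $\int|\hat v_L|^2G_L\to0$. Dominated convergence gives
\begin{equation}\label{null}
\int|\hat\psi(\xi)|^2|\xi|^{2p}G(\xi)\,d\xi=0 .
\end{equation}

For an arbitrary real $\psi\in C_c^\infty(\R^d)$, apply (\ref{null}) to a translate of $\psi(r\,\cdot)$. This gives $\int|\hat\psi|^2|\xi|^{2p}G(r\xi)d\xi=0$ for all large $r$, and by analyticity for $r=1$. Since $|\xi|^{2p}|G|$ is bounded by a polynomial, (\ref{null}) extends by density to all real Schwartz functions. Taking $\hat\psi$ to be an even bump near $\pm\xi_0$, where $G(\xi_0)\ne0$, gives a contradiction.
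\end{proof}

For positive definite $n\times n$ matrices $\Sigma,\Sigma'$, let $\mu_i$ be the eigenvalues of $\Sigma^{-1}\Sigma'$ and define the symmetric quantity
\[
D^2(\Sigma,\Sigma')=\sum_i\min(1,\log^2\mu_i).
\]
We need four standard facts. First, the Hellinger affinity of the two centered normal laws is
\begin{equation}\label{aff}
\prod_i\cosh(\tfrac12\log\mu_i)^{-1/2}\le e^{-cD^2}.
\end{equation}
Second, the matrix $(\Sigma+\Sigma')^{-1/2}(\Sigma'-\Sigma)(\Sigma+\Sigma')^{-1/2}$ has eigenvalues $\tanh(\frac12\log\mu_i)$, so its Frobenius norm is at most $D$. Hence for any matrix $U$ with $n$ rows,
\begin{equation}\label{compress}
\|U^T(\Sigma'-\Sigma)U\|_F\le D\,\|U^T(\Sigma+\Sigma')U\|_2 .
\end{equation}
Third,
\begin{equation}\label{tri}
D^2(\Sigma,\Sigma'')\le4D^2(\Sigma,\Sigma')+4D^2(\Sigma',\Sigma'').
\end{equation}
Indeed $D^2=\int_0^12t\,\#\{|\log\mu_i|>t\}dt$, and by the min--max principle the count for $(\Sigma,\Sigma'')$ at level $t$ is at most the sum of the other two counts at level $t/2$. Fourth, $(\sum\log^2\mu_i)^{1/2}$ is at most $\int\|\Sigma_t^{-1/2}\dot\Sigma_t\Sigma_t^{-1/2}\|_F\,dt$ for any smooth path of positive definite matrices from $\Sigma$ to $\Sigma'$ \cite[Theorem 6.1.6]{Bha}. Writing $D(\theta,\theta')=D(\Sigma_\theta,\Sigma_{\theta'})$, Lemma \ref{deriv} therefore gives
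\begin{equation}\label{upperD}
D^2(\theta,\theta')\lesssim\min(n,|z-z'|^2).
\end{equation}
The reverse inequality is the main step.

\begin{lemma}\label{sep}
In either setting, for all large $n$ and all $\theta,\theta'\in\Theta$,
\[
D^2(\theta,\theta')\gtrsim\min(n,|z-z'|^2).
\]
\end{lemma}

\begin{proof}
Assume $\kappa\le\kappa'$. If $\eta=\eta'$ then $f_\theta/f_{\theta'}-1\asymp(\kappa'-\kappa)\om^{-2}$. The logarithms $b_i$ of the ordered eigenvalues of $\Sigma_{\theta'}^{-1}\Sigma_\theta$ then satisfy
\begin{equation}\label{bi}
b_i\asymp(\kappa'-\kappa)\lambda_i,\qquad D^2\bigl((\eta,\kappa),(\eta,\kappa')\bigr)\asymp\sum_ib_i^2\asymp\I\,|\kappa-\kappa'|^2,
\end{equation}
where the $\lambda_i$ are those of Lemma \ref{eig} with $\gamma=2$. We claim that for general $\theta,\theta'$,
\begin{equation}\label{lead}
D^2(\theta,\theta')\gtrsim n\min(1,|\eta-\eta'|^2).
\end{equation}
We may assume $\eta\ne\eta'$.

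In setting (A) the logarithms of the eigenvalues are $a+b_i$, where $a=\tau-\tau'$. By (\ref{bi}), the inequality $|a+b_i|<|a|/2$ either never holds or confines $\lambda_i$ to an interval $[t,Rt]$, with $R$ a constant. By Lemma \ref{eig}(iii) it fails for $\gtrsim n$ indices, which proves (\ref{lead}).

In setting (B), take $L$ from Lemma \ref{contrast} and $\eps$ from Lemma \ref{full}. Then $f_\theta(\xi/\eps)=g_\zeta(\xi)$ with
\[
\zeta=\bigl(\tau+2s\log(\eps/h),\ s,\ H,\ \eps^2\kappa\bigr).
\]
For large $n$ the last coordinate is at most $1/L$. Since $\log(\eps/h)$ is bounded, $|\zeta-\zeta'|\gtrsim|\eta-\eta'|$. For each full $\eps$-cube, Lemma \ref{contrast} supplies, after translation and scaling, a vector in $\R^X$ supported in that cube. Let $U$ have these vectors as columns. Then $U^T(\Sigma_{\theta'}-\Sigma_\theta)U$ has $\gtrsim n$ diagonal entries, each of absolute value at least
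\[
L^{-1}\eps^{-d}(e^\rho+e^{\rho'})\min(1,|\zeta-\zeta'|).
\]
For any vector $y$, the dilate $v$ of $Uy$ has $[v]\le|y|$ and satisfies the moment condition of Lemma \ref{sieve}. By that lemma and (\ref{env}),
\[
y^TU^T(\Sigma_\theta+\Sigma_{\theta'})Uy\lesssim\eps^{-d}(e^\rho+e^{\rho'})\int|\hat v|^2\Psi\lesssim\eps^{-d}(e^\rho+e^{\rho'})|y|^2 .
\]
Now (\ref{compress}) gives (\ref{lead}).

Finally, (\ref{bi}), (\ref{tri}), (\ref{upperD}) and (\ref{lead}) yield
\[
\I|\kappa-\kappa'|^2\lesssim D^2(\theta,\theta')+D^2\bigl((\eta',\kappa'),(\eta,\kappa')\bigr)
\lesssim D^2(\theta,\theta')+n\min(1,|\eta-\eta'|^2)\lesssim D^2(\theta,\theta').
\]
Adding this to (\ref{lead}) proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{dich} and \ref{general}]
Take $\Omega\supset E$ and define $T$ using $f=f_1$. For finite $X\subset E$, the eigenvalues $\mu_i$ of $\Sigma[f_1]^{-1}\Sigma[f_2]$ are those of $T[f_2/f_1]$. By H\'ajek's theorem \cite{Haj}, the two Gaussian laws on $E$ are equivalent if the symmetrized Kullback divergences $\frac12\sum(\mu_i+\mu_i^{-1}-2)$ are bounded over all finite $X\subset E$, and orthogonal otherwise.

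In Theorem \ref{general} we have $\mu_i\asymp1$, so the divergence is $\asymp\|T[f_2/f_1-1]\|_F^2$. Write $f_2/f_1-1=g_1+g_2$, where $g_1\asymp\om^{-\gamma}$ everywhere and $g_2$ is bounded with compact support. By Lemma \ref{eig}(ii),
\[
\|T[g_1]\|_F^2\asymp\I_\gamma(X),\qquad\|T[g_2]\|_F^2\lesssim\|T[\om^{-d}]\|_F^2\asymp\I_d(X)\lesssim1 .
\]
It remains to see that $\sup_X\I_\gamma(X)=\I_\gamma(E)$. Choose increasing finite sets $X_j\subset E$ that eventually contain an optimal $\eps$-packing of $E$ for each rational $\eps$. Then $N(X_j,\eps)\uparrow N(E,\eps)$ at each continuity point of the monotone function $N(E,\cdot)$, and monotone convergence applies. This proves Theorem \ref{general}.

For Theorem \ref{dich}, suppose first that $\nu_1=\nu_2$ and $m_1=m_2$. We may assume $\alpha_1>\alpha_2$, and then Theorem \ref{general} applies with $\gamma=2$. In the other cases assume $\nu_2\ge\nu_1$. Then $|f_2/f_1-a|\lesssim\om^{-\gamma}$ for some $\gamma>0$ and some $a\ne1$, with $a=0$ if $\nu_2>\nu_1$. By Lemma \ref{eig}(i), the number of $\mu_i$ with $|\mu_i-a|>|1-a|/2$ is bounded independently of $X$. Since $E$ is infinite, the divergences are unbounded.
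\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{rate} and Corollary \ref{strong}]
Apply the lemmas to a slightly larger box $\Theta'$ whose interior contains $\Theta$. Tile $z$-space by cubes of a fixed small side. Across one cube, $\log m$, $s$ and $H$ vary by $O(n^{-1/2}\log n)$, and $\kappa$ varies by at most twice the side. So for large $n$ every cube meeting $\Theta$ lies in $\Theta'$.

Let $z$ be the true value and put $\Lambda(y)=d\PP_{z+y}/d\PP_z$. Under $\PP_{z+y}$, the derivative $\partial_a\log\Lambda(y)$ equals $\frac12(W^TS_aW-\tr S_a)$, where $W$ is standard normal and $S_a$ is evaluated at $z+y$. Since $\|S_a\|_F\lesssim1$, for every fixed $r$
\begin{equation}\label{mom}
\E_{z+y}|\nabla\log\Lambda(y)|^r\lesssim1 .
\end{equation}
Fix $r$ larger than the dimension of $z$. Sobolev's inequality on a cube $Q$ of the tiling, applied to $\Lambda^{3/(4r)}$, gives
\[
\sup_Q\Lambda^{3/4}\lesssim\int_Q\Lambda^{3/4}\bigl(1+|\nabla\log\Lambda|^r\bigr)dy .
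\]
By the Cauchy--Schwarz inequality, the expectation of the integrand under $\PP_z$ is at most
\[
\bigl(\E_z\Lambda^{1/2}\bigr)^{1/2}\Bigl(\E_{z+y}\bigl(1+|\nabla\log\Lambda|^r\bigr)^2\Bigr)^{1/2}\lesssim e^{-c\min(n,|y|^2)},
\]
where we used (\ref{aff}), Lemma \ref{sep} and (\ref{mom}). If the estimate falls in $Q$ then $\sup_Q\Lambda\ge1$. Apply Markov's inequality and sum over the cubes that contain a point of $\Theta$ with $|y|\ge t$. The volume of $\Theta'$ in the coordinates $z$ is at most a power of $n$, so
\[
\PP_z(|\hat z-z|\ge t)\lesssim e^{-c't^2}+n^Ce^{-cn}.
\]
This proves (\ref{tail}).

It follows that $\E\min(n,|\hat z-z|^2)\lesssim1$. On the compact set $\Theta$, both $\sigma$ and $\alpha$ are Lipschitz functions of $(\log m,s,\kappa)$. By the upper bounds in (\ref{orders}), $\I\lesssim n/\log^2n$. Therefore
\[
(\hat\sigma-\sigma)^2+(\hat\alpha-\alpha)^2\lesssim\min\bigl(1,\ |\hat\eta-\eta|^2\log^2n+|\hat\kappa-\kappa|^2\bigr)\lesssim\I^{-1}\min(n,|\hat z-z|^2),
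\]
which gives the upper bounds in (\ref{minimax}).

For the lower bounds, take two points of $\Theta$ with the same $\eta$ and with $|\kappa-\kappa'|=\delta\,\I^{-1/2}$. This is possible for a small constant $\delta$, because $\I\ge1/4$. By (\ref{bi}) and the formula in (\ref{aff}), their affinity is at least $\exp(-\sum b_i^2/16)\gtrsim1$. Their values of $\alpha$ differ by $\gtrsim\I^{-1/2}$. So do their values of $\sigma$, since $\sigma^2\kappa^\nu$ is the same at both. Le Cam's two point bound finishes the proof.

For the corollary take $t=\delta\,\I(X_j)^{1/2}$ in (\ref{tail}), with $0<\delta<1$. The probabilities are summable in $j$. So with probability one, for all large $j$, we have $|\hat\kappa-\kappa|\le\delta$ and $|\hat\eta-\eta|\lesssim\delta/\log n$. Letting $\delta\downarrow0$ along a sequence shows that the estimate of $(\log m,s,H,\kappa)$ converges.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{lan}]
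Since $\I\to\infty$ we have $n\to\infty$, and for bounded $y$ the point $z+y$ eventually lies in $\Theta$. Index $\Sigma$ by $z$ and put
\[
R(y)=\Sigma_z^{-1/2}\Sigma_{z+y}\Sigma_z^{-1/2}-\Id .
\]
By Lemma \ref{deriv}, $|\frac d{dt}\log u^T\Sigma_{z+ty}u|\lesssim|y|\,\I^{-1/4}$ for every $u\ne0$. Thus $\|R(y)\|_2\to0$. Taylor's formula and the bound on $S_{ab}$ then give $\|R(y)-\sum y_aS_a\|_F\to0$, with $S_a$ evaluated at $z$. Both limits are uniform for bounded $y$.

Now $(J_n)_{ab}=\frac12\tr S_aS_b$ is bounded, and
\[
D^2(\Sigma_z,\Sigma_{z+y})=\|R(y)\|_F^2+o(1)=2y^TJ_ny+o(1).
\]
Lemma \ref{sep} with $|y|=1$ bounds the eigenvalues of $J_n$ from below.

With $W$ standard normal under $\PP_z$, and $R=R(y)$ for a fixed $y$,
\begin{align*}
\log\Lambda(y)&=-\tfrac12\log\det(\Id+R)+\tfrac12W^T\{\Id-(\Id+R)^{-1}\}W\\
&=\tfrac12(W^TRW-\tr R)-\tfrac14\tr R^2+o_P(1).
\end{align*}
Indeed the remainder has mean $O(\|R\|_2\|R\|_F^2)$ and variance $O(\|R\|_2^2\|R\|_F^2)$. This is (\ref{LAN}) for fixed $y$. For a unit vector $e$, the variable $e^TJ_n^{-1/2}\dot\ell_n$ has variance one. It is a weighted sum of independent centered $\chi^2_1$ variables with weights $O(\I^{-1/4})$. Lyapunov's theorem gives $J_n^{-1/2}\dot\ell_n\to\mathcal N(0,\Id)$.

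For uniformity, let $B$ be a ball and let $r$ exceed the dimension of $z$. By (\ref{mom}),
\[
\E_z\int_B|\nabla\Lambda^{1/r}|^rdy=r^{-r}\int_B\E_{z+y}|\nabla\log\Lambda|^rdy=O(1).
\]
By Morrey's inequality, $\Lambda^{1/r}$ is H\"older continuous on $B$ with a fixed exponent and a constant that is $O_P(1)$. The same is true of $\exp\{(y^T\dot\ell_n-\frac12y^TJ_ny)/r\}$, whose reciprocal is also $O_P(1)$ uniformly on $B$. Convergence on finite nets therefore gives (\ref{LAN}) uniformly on $B$.

Finally $\hat z-z=O_P(1)$ by Theorem \ref{rate}. The quadratic in (\ref{LAN}) is uniformly strictly concave, with maximizer $J_n^{-1}\dot\ell_n=O_P(1)$. Hence $\hat z-z=J_n^{-1}\dot\ell_n+o_P(1)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{four}]
Let $b(\omega)=(\kappa+\omega^TA\omega)^{-1}$. The Fisher information for $\kappa$ is $\frac12s^2\|T[b]\|_F^2$. We show below that
\begin{equation}\label{weyl}
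\|T[b]\|_F^2=\|PbP\|_{HS}^2\sim\frac{|\Omega|\log n}{32\pi^2},
\end{equation}
where $HS$ denotes the Hilbert--Schmidt norm. Granting this, $\I\asymp\log n$ by Lemma \ref{eig}(ii), and Theorem \ref{lan} applies.

By Lemma \ref{eig}(i) and $N(X,\eps)\lesssim\eps^{-4}$, the $i$th eigenvalue of $T[b]$ is $\lesssim i^{-1/2}$. If $|g|\lesssim w$, then $\tr T[g]^4\le\|T[g^2]\|_F^2\lesssim n$ by Lemma \ref{deriv}. H\"older's inequality for Schatten norms gives
\[
|\tr T[g]T[b]|\lesssim n^{1/4}\Bigl(\sum_{i\le n}i^{-2/3}\Bigr)^{3/4}\lesssim n^{1/2}.
\]
So the entries of $J_n$ linking $\eta$ to $\kappa$ are $O(\I^{-1/2})$. By Theorem \ref{lan} and (\ref{weyl}),
\[
\sqrt{\log n}\,(\hat\kappa-\kappa)\to\mathcal N\bigl(0,\ 64\pi^2/(s^2|\Omega|)\bigr).
\]
The errors in $\log m$ and $s$ are $O_P(n^{-1/2}\log n)$. Both assertions of the theorem now follow by the delta method.

It remains to prove (\ref{weyl}). Since $\det A=1$, we have $\int_{|\omega|\le r}b^2\sim2\pi^2\log r$. For a real nonzero $\chi\in C_c^\infty(\R^4)$, let $\mathcal G$ be the operator with kernel
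\[
\mathcal G(\omega,\omega')=(2\pi)^{-4}\hat\chi(\omega-\omega')\{f(\omega)/f(\omega')\}^{1/2}.
\]
It sends $f^{1/2}\hat u$ to $f^{1/2}\widehat{\chi u}$. The bounds $|\nabla\log f|\lesssim\om^{-1}$ and $\langle\omega'\rangle\lesssim\om\langle\omega-\omega'\rangle$ give
\[
\bigl|\{f(\omega)/f(\omega')\}^{1/2}-1\bigr|\lesssim\frac{\langle\omega-\omega'\rangle^{s+2}}{\max(\om,\langle\omega'\rangle)} .
\]
Because $\hat\chi$ decays rapidly, this has two consequences. The squared $L^2$ norms of the rows and of the columns of the kernel tend at infinity to $c_\chi=(2\pi)^{-4}\int\chi^2$. Also, by Young's inequality, $\mathcal G$ is bounded, and its norm on functions supported in $\{|\omega'|\ge r\}$ is at most $\sup|\chi|+O(1/r)$.

For the upper bound take $\chi=1$ on $\Omega$, so that $\mathcal GP=P$. Let $b_1$ equal $b$ on $\{|\omega|\le n^{1/4}\}$ and zero elsewhere. As $P$ has rank $n$, we have $\|P(b-b_1)P\|_{HS}\le\sqrt n\sup|b-b_1|=O(1)$. Also
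\[
\|Pb_1P\|_{HS}^2=\|Pb_1\mathcal GP\|_{HS}^2\le\|b_1\mathcal G\|_{HS}^2\sim c_\chi\int b_1^2\sim\frac{\log n}{32\pi^2}\int\chi^2 .
\]
Since $\partial\Omega$ is null, $\int\chi^2$ can be taken arbitrarily close to $|\Omega|$.

For the lower bound take $0\le\chi\le1$ with compact support in $\Omega$, and fix $0<a<1/4$. The column $\mathcal G_{\omega'}=\mathcal G(\cdot,\omega')$ equals $(2\pi)^{-4}f(\omega')^{-1/2}f^{1/2}\hat\mu$, where $d\mu=\chi(x)e^{-i\omega'\cdot x}dx$. We approximate $\mu$ by a measure on $X$.

Fix an integer $p\ge s$. Fix $L$ so large that, for every choice of one point in each of the $L^4$ subcubes of the unit cube, the empirical Gram matrix of the monomials of degree less than $p$ has a uniformly bounded inverse. By the hypothesis on the designs there is an $\eps=n^{-1/4+o(1)}$ for which every $\eps$-cube meeting the support of $\chi$ is $L$-full. In each of these $O(\eps^{-4})$ cubes we can then match the moments of $\mu$ of degree less than $p$ by a complex measure on the design points of that cube, with total variation $O(\eps^4)$. Let $u$ be the sum of these measures. The dilate $v$ of $\mu-u$ has $[v]^2\lesssim\eps^4$, so Lemma \ref{sieve} gives
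\[
\int|\hat\mu-\hat u|^2f\lesssim\eps^{2s-4}\int|\hat v|^2|\xi|^{-2s}d\xi\lesssim\eps^{2s}.
\]
Thus $\|\mathcal G_{\omega'}-P\mathcal G_{\omega'}\|_{L^2}\lesssim(\eps\langle\omega'\rangle)^s$, which tends to zero uniformly on the annulus $\mathcal A=\{\log n\le|\omega'|\le n^a\}$.

It follows that, uniformly on $\mathcal A$, the function $|P\mathcal G_{\omega'}|^2$ has mass $c_\chi+o(1)$ on $\{|\omega-\omega'|\le|\omega'|^{1/2}\}$. On that set $b(\omega)=(1+o(1))b(\omega')$. Since $b\ge0$, the Cauchy--Schwarz inequality gives
\[
\|PbP\mathcal G_{\omega'}\|_{L^2}^2\ge\frac{\bigl(\int b\,|P\mathcal G_{\omega'}|^2\bigr)^2}{\|\mathcal G_{\omega'}\|_{L^2}^2}\ge(c_\chi-o(1))\,b(\omega')^2 .
\]
The operator $\mathcal G1_{\mathcal A}$ has norm at most $1+o(1)$. Integrating over $\mathcal A$, we obtain
\[
(1+o(1))\|PbP\|_{HS}^2\ge\|PbP\mathcal G1_{\mathcal A}\|_{HS}^2\ge(c_\chi-o(1))\,2\pi^2a\log n .
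\]
Letting $a\uparrow1/4$ and $\int\chi^2\uparrow|\Omega|$ proves (\ref{weyl}).
\end{proof}

\end{document}
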